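\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\bO}{\mathbf{\Omega}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\orb}[2]{\langle #1 \mid #2\rangle}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\acl}{acl}
\DeclareMathOperator{\rk}{rk}
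\DeclareMathOperator{\rej}{rej}
\DeclareMathOperator{\dist}{dist}

\title{Every locally characterized code with few orbits is testable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G$ be a permutation group on a finite set $\Omega$ with a bounded number of orbits on $\Omega^4$. We make no other assumption about the structure of $\Omega$. We prove that if $G$ is transitive, then every $G$-invariant code over a fixed alphabet that is locally characterized and has constant relative distance is locally testable. The code need not be linear, and the test rejects with probability proportional to the distance from the code. Alon, Kaufman, Krivelevich, Litsyn and Ron conjectured that a condition on pairs would guarantee testability, and this is known to be false. Our theorem shows that a condition on quadruples does.

We also prove that every locally characterized monotone $G$-invariant property is testable. Both results follow from a removal lemma for an arbitrary orbit of $G$ on $k$-tuples. It extends the removal lemmas for the symmetric group and for the general linear group over a fixed field to every group with few orbits.

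The proof uses the theory of finite structures with few types, due to Cherlin and Hrushovski, to place each orbit inside a product space. We then show that a symmetric subset of this space that can be approximated by unions of cylinder intersections must contain a large cylinder intersection.
\end{abstract}

\section{Introduction}

A property tester reads a few values of a function and decides whether the function has a given property or is far from every function that has it \cite{BLR93,GGR98}. Many of the properties known to have such testers are highly symmetric, and a basic question in the area is whether symmetry is the reason \cite{AKKLR05,KS08,Sud10,GK11}.

The answer is yes for two families of groups. Local characterization implies testability for properties of hypergraphs, which are invariant under the symmetric group \cite{AS08,RS09,AT10}. Bhattacharyya, Fischer, Hatami, Hatami and Lovett \cite{BFHHL13} proved the same for the affine group of $\F_p^n$, and Tidor and Zhao \cite{TZ22} for the linear group. Each proof is built on the combinatorics of its own domain.

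One would like a criterion stated in terms of the group alone. The first candidate was $2$-transitivity, proposed for linear codes in \cite{AKKLR05}. It turned out to be insufficient \cite{GKS13}, even for locally characterized codes \cite{BMSS11}. In this paper we give a criterion that works for all codes of constant distance and for all monotone properties. It asks only that the group have a bounded number of orbits on quadruples.

\subsection{Testability and Invariances}

Let $\Omega$ be a finite set and let $[R]=\{1,\dots,R\}$. A \emph{property} is a set $\cP$ of functions $\Omega\to[R]$. We write $\dist(f,\cP)$ for the least fraction of the values of $f$ that must be changed to reach $\cP$, and put $\dist(f,\emptyset)=1$.

\begin{definition}[Constraint systems]
A \emph{$q$-local constraint} is a pair $(x,\sigma)\in\Omega^q\times[R]^q$. A function $f$ \emph{violates} it if $f(x_i)=\sigma_i$ for every $i$. A set $\cC$ of such constraints \emph{characterizes} the property $\cP(\cC)$ of violating none of them. The group $\Aut(\cC)$ consists of the permutations of $\Omega$ that preserve $\cC$. We say that $\cC$ has \emph{parameters $(N,q,R)$} if $\Aut(\cC)$ has at most $N$ orbits on $\Omega^4$.
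\end{definition}

Suppose that $\cP$ is characterized by $q$-local constraints and is invariant under a group $G$ with at most $N$ orbits on $\Omega^4$. Then the set of all $q$-local constraints that no member of $\cP$ violates characterizes $\cP$ and has parameters $(N,q,R)$.

\begin{definition}[The orbit test]
Choose an orbit of $\Aut(\cC)$ on $\cC$ uniformly at random, and then a uniformly random constraint in that orbit. Reject $f$ if it violates the constraint. The rejection probability is denoted $\rej(f)$. It is $0$ if $\cC$ is empty.
\end{definition}

This test makes $q$ queries and always accepts members of $\cP(\cC)$. It is a \emph{proximity-oblivious test} \cite{GR11} if $\rej(f)$ is bounded below by a positive function of $\dist(f,\cP(\cC))$ that does not depend on $|\Omega|$. A property with any one-sided proximity-oblivious test is locally characterized, since the views that cause rejection are constraints. Our concern is the converse.

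The following actions have boundedly many orbits on quadruples as $n$ grows, when $r$, $m$ and the finite field $\F$ are fixed:
\begin{itemize}
\item the symmetric group $S_n$ on $r$-element sets;
\item the linear and affine groups of $\F^n$ on points, $r$-tuples or $r$-dimensional subspaces;
\item the symplectic, orthogonal and unitary groups on vectors or totally isotropic $r$-dimensional subspaces;
\item the group $\mathrm{GL}_n(\Z/m\Z)$ on $(\Z/m\Z)^n$.
\end{itemize}
The condition is also preserved by direct products and by imprimitive wreath products.

\subsection{Locally Characterized Codes}

A property is a \emph{code of relative distance $\Delta$} if any two distinct members differ on at least $\Delta|\Omega|$ points. The result in the title is the following.

\begin{theorem}\label{thm:code}
For all $N,q,R$ and $0<\Delta\le1$ there is $c>0$ such that the following holds. Let $\cC$ have parameters $(N,q,R)$. Suppose that $\Aut(\cC)$ is transitive on $\Omega$ and that $\cP(\cC)$ has relative distance $\Delta$. Then every $f:\Omega\to[R]$ satisfies
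\[
\rej(f)\ \ge\ c\cdot\dist(f,\cP(\cC)).
\]
\end{theorem}

Thus, among codes of constant distance whose group is transitive with few orbits on quadruples, those with a proximity-oblivious test are exactly the locally characterized ones. Quadruples cannot be replaced by pairs. The codes of \cite{BMSS11} are $2$-transitive, are locally characterized and have constant distance, but they are not locally testable. We do not know whether triples suffice.

\subsection{Monotone Properties}

Call $\cC$ \emph{monotone} if the symbol $R$ occurs in none of its patterns $\sigma$. For $R=2$ this describes a subset of $\Omega$ that avoids a family of configurations, as in triangle-freeness.

\begin{theorem}\label{thm:monotone}
For all $N,q,R$ and $\eps>0$ there is $\delta>0$ such that the following holds. If $\cC$ is monotone with parameters $(N,q,R)$ and $\rej(f)\le\delta$, then $\dist(f,\cP(\cC))\le\eps$.
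\end{theorem}

\subsection{General Properties}

Both theorems are deduced from a statement about arbitrary constraint systems. It says that a function that passes the test looks like a member of the property on \emph{every} bounded set of points, once a few points are erased.

\begin{theorem}\label{thm:local}
For all $N,q,R,K$ and $\eps>0$ there is $\delta>0$ such that the following holds. If $\cC$ has parameters $(N,q,R)$ and $\rej(f)\le\delta$, then there is $Z\subseteq\Omega$ with $|Z|\le\eps|\Omega|$ such that, on every nonempty set of at most $K$ points outside $Z$, the function $f$ agrees with some member of $\cP(\cC)$.
\end{theorem}

In particular, the orbit test is proximity-oblivious whenever the extendability of a partial function to a member of $\cP(\cC)$ is decided by its restrictions to $K$ points. It is natural to expect that no such assumption is needed.

\begin{conjecture}\label{conj}
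Theorem~\ref{thm:monotone} holds without the assumption that $\cC$ is monotone.
\end{conjecture}

We do not prove this conjecture. What is missing is a way to fill in the erased values for a general property. So our results cover many more groups than \cite{BFHHL13,TZ22}, but they do not contain the theorems of those papers, which allow all properties.

\subsection{Formal version of the Main Result}

The source of all the results above is a removal lemma.

\begin{theorem}[Main theorem]\label{thm:removal}
For all $N,k$ and $\eps>0$ there is $\delta>0$ such that the following holds. Let $G$ act on a finite set $\Omega$ with at most $N$ orbits on $\Omega^4$. Let $O$ be an orbit of $G$ on $\Omega^k$, and let $O_i\subseteq\Omega$ be its projection to the $i$th coordinate. Suppose that $S_1,\dots,S_k\subseteq\Omega$ satisfy
\[
|O\cap(S_1\times\dots\times S_k)|\le\delta|O|.
\]
Then there are sets $Z_i\subseteq O_i$ with $|Z_i|\le\eps|O_i|$ such that $O$ is disjoint from $\prod_i(S_i\setminus Z_i)$.
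\end{theorem}

For $S_n$ acting on $r$-element sets this is the hypergraph removal lemma. For $\mathrm{GL}_n(\F)$ acting on vectors it is the removal lemma for solutions in general position of a linear system over $\F$. Here is a further example, in which the hypothesis on orbits follows from Witt's theorem.

\begin{corollary}
Fix a finite field $\F$ and integers $1\le r<s$. Let $S$ be a family of totally isotropic $r$-dimensional subspaces of a symplectic space of dimension $2n$ over $\F$. Call a totally isotropic $s$-dimensional subspace \emph{full} if all of its $r$-dimensional subspaces belong to $S$. If an $o(1)$ fraction of these $s$-dimensional subspaces are full, then after removing from $S$ an $o(1)$ fraction of all totally isotropic $r$-dimensional subspaces, none is full.
\end{corollary}

Our proofs use compactness, so they give no explicit bounds. Through \cite{CH03} they also depend on the classification of finite simple groups.

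\subsection{Overview of Proofs}

\subsubsection{Removal}

We would like to parametrize the orbit $O$ by a product space so that the $i$th point of the tuple depends only on the $i$th face of the product. The hypergraph removal lemma would then apply. For linear systems such a parametrization is written down by hand \cite{KSV12,Sha10}, but here there are no coordinates to work with.

Instead, we double a tuple of $O$ over its first point, double the result over all copies of the second point, and so on. This gives a cube of $2^k$ tuples in which the $i$th point is constant along direction $i$. The theory of \cite{CH03} supplies a rank function that obeys the modular law, as the dimension of subspaces does. We use this law to show that the cube has the largest possible rank. It follows that the conjugates of the cube form a set $X^*$ of positive density in a product space $X$.

The main difficulty is that $X^*$ is not all of $X$. In a symplectic space, for example, a random choice of parameters gives the wrong inner products. Membership in $X^*$ may depend on all the coordinates, so it is not an edge of the hypergraph. Regularity would let us approximate the relevant part of $X$ by a union of \emph{boxes}, meaning intersections of cylinders over the faces. This is not enough. The number of copies guaranteed by hypergraph removal is far below the error of the approximation, so all of them could lie in the error set.

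We show that symmetry eliminates the error. An invariant set of positive measure that can be approximated by unions of boxes \emph{contains} a box of positive measure, up to a null set (Theorem~\ref{thm:box}). The reason is that certain conditional probabilities are invariant and hence take finitely many values, so when they are small they vanish. We apply hypergraph removal inside a random translate of this box.

\subsubsection{Testability}

To prove Theorem~\ref{thm:local}, we remove all copies of every rare pattern on $K$ points. A pattern that remains has positive density, so it occurs inside large substructures on which $f$ violates nothing. For a code, the value at a point is determined by the values at boundedly many well-spread points. We use these to fill in the erased values. Theorem~\ref{thm:local} then shows that the result satisfies every constraint.

\subsection{Comparison with Previous Work}

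Kaufman and Sudan \cite{KS08} proved that linear affine-invariant codes defined by a single orbit of constraints are testable. Their bounds are explicit and hold uniformly over all finite fields, which is a range that our hypothesis does not cover. Our theorem needs neither linearity nor an algebraic domain. The results of \cite{BFHHL13,TZ22} allow nonlinear properties, and they rest on higher-order Fourier analysis over $\F_p^n$. Goldreich and Kaufman \cite{GK11} showed that in general a property generated by a few orbits of local constraints need not have a proximity-oblivious test. We know of no earlier general testability theorem whose assumption on the group is only a bound on its number of orbits.

The hypergraph removal lemma is due to Gowers \cite{Gow07} and to Nagle, R\"odl, Schacht and Skokan \cite{NRS06,RS06}. We use it as a black box. Arithmetic removal lemmas were proved by Green \cite{Gre05}, Kr\'al', Serra and Vena \cite{KSV12}, Shapira \cite{Sha10}, Szegedy \cite{Sze10} and Vena \cite{Ven17}. The averaging step that turns deleted hyperedges into deleted points is taken from the last four of these papers. Our cubes are modeled on those of Host and Kra \cite{HK05}, and our use of ultraproducts follows Elek and Szegedy \cite{ES12}. The self-correction step for codes goes back to \cite{BLR93}.

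Groups with few orbits were studied by Kantor, Liebeck and Macpherson \cite{KLM89} and then by Cherlin and Hrushovski \cite{CH03}. Lemma~\ref{lem:size} is a case of a principle of Garc\'{\i}a, Macpherson and Steinhorn \cite{GMS15}, and we include its proof. The closest relatives of Theorem~\ref{thm:box} that we know are the regularity lemma of Chevalier and Levi for hypergraphs definable over finite fields \cite{CL22}, and the higher amalgamation theorem of Evans \cite{Eva23}.

\subsection{Organization}

Section~\ref{sec:prep} collects the results we quote and relates rank to orbit size. Section~\ref{sec:box} proves the theorem on boxes. Section~\ref{sec:removal} constructs the product space and proves Theorem~\ref{thm:removal}. Section~\ref{sec:testing} proves the testing results.

\section{Preparation}\label{sec:prep}

\subsection{Notation}

We write $ab$ for the concatenation of tuples and $G_a$ for the pointwise stabilizer of a tuple $a$. For $S\subseteq[k]$ we put $a_S=(a_s)_{s\in S}$. Symmetric difference is denoted $\triangle$.

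We use basic notions of model theory. An \emph{imaginary} is a class of an equivalence relation on tuples that is definable without parameters. The \emph{algebraic closure} $\acl(A)$ is the set of imaginaries having finitely many conjugates over $A$.

\subsection{Finite structures with few orbits}

\begin{theorem}[Cherlin and Hrushovski \cite{CH03}]\label{thm:CH}
Fix a finite relational language and an integer $N$. Let $\Omega_1,\Omega_2,\dots$ be finite structures with $|\Omega_n|\to\infty$ such that each $\Aut(\Omega_n)$ has at most $N$ orbits on $\Omega_n^4$. After passing to a subsequence and to isomorphic copies, the $\Omega_n$ form an increasing chain of substructures whose union $M$ has the following properties.
\begin{enumerate}
\item[(i)] For every $k$ there are finitely many types of $k$-tuples in $M$. Two tuples from $\Omega_n$ have the same type in $M$ if and only if they lie in the same orbit of $\Aut(\Omega_n)$.
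\item[(ii)] The theory of $M$ is supersimple of finite rank and modular, and it satisfies the independence theorem over algebraically closed sets.
\item[(iii)] There are finitely many real sequences $t_1(n),\dots,t_s(n)$ with the following property. If $D\subseteq M^k$ is definable with parameters, then for large $n$ the number $|D\cap\Omega_n^k|$ is given by a real polynomial in $t_1(n),\dots,t_s(n)$. The degree of this polynomial is bounded in terms of $k$.
\end{enumerate}
\end{theorem}

We indicate where these facts are found. Theorem~6 of \cite{CH03} divides the structures into finitely many families of \emph{envelopes}. Within a family, an envelope is determined by finitely many dimensions, and it embeds homogeneously in any envelope with larger dimensions. Choosing a subsequence with nondecreasing dimensions gives (i). Part (ii) is contained in Theorems~2 and~5 and Chapter~5 of \cite{CH03}. Part (iii) is Proposition~5.2.2 there, and the version with parameters is worked out by Wolf \cite[Section~4]{Wol20}. The degree is bounded because the same polynomial serves as the dimensions vary independently, while $D$ has at most $|\Omega|^k$ points in an envelope $\Omega$.

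Here is what we use from (ii). There is a rank $\rk(A/B)\in\Z_{\ge0}$, defined when $A$ lies in the algebraic closure of a finite set. It is invariant under elementary maps, it depends only on algebraic closures, and it does not increase when $B$ grows. We say that $A$ and $B$ are \emph{independent over $C$} if $\rk(A/BC)=\rk(A/C)$. This relation is symmetric in $A$ and $B$. In a sufficiently saturated model the following hold.
\begin{description}
\item[Additivity.] $\rk(AB/C)=\rk(A/BC)+\rk(B/C)$.
\item[Extension.] Given $a,B,C$, there is $a'$ with the same type as $a$ over $C$ that is independent of $B$ over $C$.
\item[Modularity.] Algebraically closed sets $A$ and $B$ are independent over $A\cap B$.
\item[Independence theorem.] Let $C$ be algebraically closed and let $b_1,b_2$ be independent over $C$. Suppose that $a_1,a_2$ have the same type over $C$ and that $a_i$ is independent of $b_i$ over $C$. Then some $a$ is independent of $b_1b_2$ over $C$ and has the same type as $a_i$ over $Cb_i$ for $i=1,2$.
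\end{description}

\subsection{Ultraproducts}\label{sec:ultra}

For the rest of the paper, fix a chain as in Theorem~\ref{thm:CH} and a nonprincipal ultrafilter. Let $\bO$ and $\bG$ be the ultraproducts of the sets $\Omega_n$ and of the groups $\Aut(\Omega_n)$. By (i), $\bO$ is an $\aleph_1$-saturated elementary extension of $M$, and the orbits of $\bG$ on $\bO^k$ are exactly the types. In particular, there are finitely many orbits for each $k$.

An \emph{internal} set is an ultraproduct of finite sets, and internal functions and groups are defined in the same way. Sizes, probabilities and averages on internal sets are hyperreal numbers. For positive hyperreals we write $s\ll t$ if $s/t$ is infinitesimal, and $s\asymp t$ if neither $s\ll t$ nor $t\ll s$.

The standard part of normalized counting measure on a nonempty internal set extends to a probability measure $\mu$, the Loeb measure. An internal subset is null exactly when its density is infinitesimal. Bounded measurable functions can be approximated in $L^1$ by internal ones, and Fubini's theorem holds on products. See \cite{ES12} for these facts.

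\begin{lemma}\label{lem:invariant}
Let an internal group $\Gamma$ act on an internal set $X$ with finitely many orbits. Let $\phi$ be bounded and measurable, and suppose that for each $\gamma\in\Gamma$ we have $\phi\circ\gamma=\phi$ almost everywhere. Then $\phi$ agrees almost everywhere with a function that is constant on orbits.
\end{lemma}

\begin{proof}
Choose a bounded internal $\psi$ with $\|\phi-\psi\|_1<\eta$. Then $\|\psi\circ\gamma-\psi\|_1<2\eta$ for every $\gamma$. The internal average $\bar\psi$ of the functions $\psi\circ\gamma$ is constant on orbits, and $\|\phi-\bar\psi\|_1\le3\eta$. The functions that are constant on orbits form a finite-dimensional space, which is closed in $L^1$. Now let $\eta\to0$.
\end{proof}

\subsection{Rank and size}

For finite tuples $a,c$, which may contain imaginaries, let $\orb{a}{c}$ be the size of the orbit $\bG_c\cdot a$. It is finite exactly when $a$ lies in $\acl(c)$. We have $\orb{ab}{c}=\orb{a}{c}\orb{b}{ac}$, and therefore
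\begin{equation}\label{eq:sym}
\frac{\orb{a}{bc}}{\orb{a}{c}}=\frac{\orb{b}{ac}}{\orb{b}{c}}\le1 .
\end{equation}

\begin{lemma}\label{lem:size}
Let $a,b,c$ be finite tuples from $\bO$. Then $a$ and $b$ are independent over $c$ if and only if $\orb{a}{bc}\asymp\orb{a}{c}$.
\end{lemma}

\begin{proof}
Suppose that $a$ and $b$ are not independent over $c$. By modularity there is an imaginary $e\in\acl(ac)\cap\acl(bc)$ outside $\acl(c)$. Then
\[
\orb{a}{bc}\le\orb{e}{bc}\orb{a}{ce}=\orb{e}{bc}\,\frac{\orb{a}{c}\orb{e}{ac}}{\orb{e}{c}}\ll\orb{a}{c}.
\]

Now suppose that they are independent but that the ratio in \eqref{eq:sym} is infinitesimal. Put $C=\acl(c)$. Only finitely many equivalence relations on tuples of the length of $b$ are definable over $c$. So the orbit $\bG_c\cdot b$ splits into finitely many types over $C$, which are internal sets of equal size. Each of them meets only finitely many orbits of the stabilizer of any finite tuple. We can therefore choose $b_1,b_2,\dots$, all with the same type as $b$ over $C$, such that
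\[
\orb{b_j}{c\,b_1\dots b_{j-1}}\asymp\orb{b}{c}\qquad\text{for all }j.
\]
By the first paragraph, $b_j$ is independent of $b_1\dots b_{j-1}$ over $c$.

Fix $m$. Repeated use of the independence theorem gives $a'$ such that $a'b_j$ has the same type over $c$ as $ab$, for every $j\le m$. By \eqref{eq:sym},
\[
\frac{\orb{a'}{c\,b_1\dots b_j}}{\orb{a'}{c\,b_1\dots b_{j-1}}}
=\frac{\orb{b_j}{a'c\,b_1\dots b_{j-1}}}{\orb{b_j}{c\,b_1\dots b_{j-1}}}
\le\frac{\orb{b}{ac}}{\orb{b_j}{c\,b_1\dots b_{j-1}}},
\]
and the right side is infinitesimal. Hence the $m$ numbers $\orb{a'}{c\,b_1\dots b_j}$ are linearly independent over the reals. They are sizes of definable subsets of $\bO^k$, where $k$ is the length of $a$, and the parameters may be conjugated into $M$. By Theorem~\ref{thm:CH}(iii), all such sizes lie in a real vector space of finite dimension that does not depend on $m$. This is a contradiction for large $m$.
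\end{proof}

\subsection{Hypergraph removal}

We use the hypergraph removal lemma in the following form.

\begin{theorem}[{\cite[Theorem~1.13]{Tao06}}]\label{thm:hyper}
Fix a finite index set and distinct subsets $e_1,\dots,e_k$ of it, all of the same size. For every $\eps>0$ there is $\delta>0$ such that the following holds. Let $X$ be a product of nonempty finite sets over this index set, and let $T_i\subseteq X$ depend only on the coordinates in $e_i$. If $|\bigcap_iT_i|\le\delta|X|$, then there are sets $D_i\subseteq X$, depending only on the coordinates in $e_i$, with $|D_i|\le\eps|X|$ and $\bigcap_i(T_i\setminus D_i)=\emptyset$.
\end{theorem}

\section{Invariant Subsets of Product Spaces}\label{sec:box}

Let $X=\prod_{J\subseteq[k]}F_J$, where the $F_J$ are nonempty internal sets. For $u\in X$ and $L\subseteq[k]$, write $u|_L=(u_J)_{J\subseteq L}$. An \emph{$L$-cylinder} is an internal subset of $X$ in which membership depends only on $u|_L$.

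Let $\cI$ be a family of subsets of $[k]$. An \emph{$\cI$-box} is a set $\bigcap_{L\in\cI}C_L$, where each $C_L$ is an $L$-cylinder. Let $\cB_\cI$ be the $\sigma$-algebra generated by the $\cI$-boxes and the null sets.

\begin{definition}[Tame action]
An action of an internal group $\Gamma$ on $X$ is \emph{tame} if it has the following two properties.
\begin{enumerate}
\item[(i)] For all $\gamma\in\Gamma$ and $L\subseteq[k]$, the tuple $(\gamma u)|_L$ depends only on $u|_L$.
\item[(ii)] For every positive integer $m$, the group $\Gamma$ has finitely many orbits on $X^m$.
\end{enumerate}
\end{definition}

A tame action sends $L$-cylinders to $L$-cylinders, so it preserves each $\cB_\cI$. By Lemma~\ref{lem:invariant}, the conditional expectation on $\cB_\cI$ of a bounded invariant function can be taken to be constant on orbits. In particular, it takes finitely many values.

\begin{theorem}[Invariant sets contain boxes]\label{thm:box}
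Let $\Gamma$ act tamely on $X$, and let $\cI$ be closed under taking subsets. Let $A$ be a union of orbits with $A\in\cB_\cI$ and $\mu(A)>0$. Then there is an $\cI$-box $C$ with $\mu(C)>0$ and $\mu(C\setminus A)=0$.
\end{theorem}

\begin{proof}
We use induction on $|\cI|$, for all tame actions at once. If $\cI$ is empty, then $\mu(A)=1$ and we take $C=X$. Otherwise let $I$ be a maximal member of $\cI$, and put $\cI'=\cI\setminus\{I\}$.

\paragraph{Doubling the space.}
Write the points of $X$ as $(y,v)$, where $y$ lists the coordinates $J\subseteq I$ and $v$ lists the others. Let $\widetilde X$ be the set of triples $(y,v,v')$. We identify it with the set of pairs $(u,u')\in X^2$ with $u|_I=u'|_I$, on which $\Gamma$ acts diagonally.

We regard $\widetilde X$ as a product indexed by the subsets of $[k]$. The coordinates of $(y,v)$ keep their indices, and the coordinate $v'_J$ is merged into the coordinate with index $J\cap I$. With this convention, restricting $(u,u')$ to $L$ gives the same information as the pair
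\[
\bigl(u|_L,\ u'|_{L\cup([k]\setminus I)}\bigr).
\]
Hence the action on $\widetilde X$ is tame. We note three further consequences.
\begin{enumerate}
\item[(a)] An $L$-cylinder of $X$, applied to either $u$ or $u'$, gives an $L$-cylinder of $\widetilde X$.
\item[(b)] Every internal condition on $u'=(y,v')$ gives an $I$-cylinder of $\widetilde X$.
\item[(c)] Fixing $v'$ turns an $L$-cylinder of $\widetilde X$ into an $L$-cylinder of $X$.
\end{enumerate}

Let $\cL$ be the $\sigma$-algebra $\cB_{\cI'}$ of $\widetilde X$, and define
\[
e=\E\bigl[1_A(y,v')\bigm|\cL\bigr],\qquad
d=\E\bigl[1_A(y,v')\,(1-1_A(y,v))\bigm|\cL\bigr].
\]
We take both functions to be constant on orbits. Then $B=\{d=0,\ e>0\}$ is a union of orbits and belongs to $\cL$.

\paragraph{The set $B$ has positive measure.}
Suppose that $B$ is null. Since $d$ takes finitely many values and $e\le1$, there is $c>0$ with $d\ge ce$ almost everywhere.

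Let $\eta>0$. Choose a finite Boolean combination $A'$ of cylinders with indices in $\cI$ such that $\mu(A\triangle A')<\eta$. Let $\theta(y,v)$ record which of these cylinders with indices in $\cI'$ contain $(y,v)$. Then $\theta$ takes finitely many values, and $1_{A'}(y,v)$ is determined by $y$ and $\theta(y,v)$. For each value $t$, put
\[
p_t(y)=\mu\{v:\theta(y,v)=t\}.
\]
The function $p_t$ is $\cL$-measurable. Indeed, for independent uniform $v_1,\dots,v_m$, the average of the indicators $1[\theta(y,v_j)=t]$ differs from $p_t(y)$ by at most $1/m$ in expected mean square. For fixed $v_j$, each of these indicators is a Boolean combination of cylinders with indices in $\cI'$.

Define
\[
W(y,v,v')=\sum_t\frac{1[\theta(y,v)=t]\cdot1[\theta(y,v')=t]}{p_t(y)},
\]
where terms with $p_t(y)=0$ are omitted. This function is nonnegative and, by (a), $\cL$-measurable. Its integral over $v'$ equals $1$ for almost every $(y,v)$, and the same holds with $v$ and $v'$ exchanged. So under the probability measure with density $W$, both $(y,v)$ and $(y,v')$ have distribution $\mu$. Where $W\neq0$ we have $1_{A'}(y,v)=1_{A'}(y,v')$. It follows that
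\[
c\,\mu(A)=c\,\E[We]\le\E[Wd]=\E\bigl[W\,1_A(y,v')(1-1_A(y,v))\bigr]\le2\eta .
\]
As $c$ does not depend on $\eta$, this is a contradiction.

\paragraph{Finding the box.}
By induction, there is an $\cI'$-box $C_0\subseteq\widetilde X$ of positive measure that lies in $B$ up to a null set. Let $C_1$ be the set of $(y,v,v')\in C_0$ with $(y,v')\in A$. By (b) it is an $\cI$-box. Moreover,
\[
\mu(C_1)=\E[1_{C_0}e]>0,\qquad
\mu\{(y,v,v')\in C_1:(y,v)\notin A\}=\E[1_{C_0}d]=0 .
\]
By Fubini's theorem, there is a value of $v'$ at which the slice of $C_1$ has positive measure and lies in $A$ up to a null set. By (c), this slice is an $\cI$-box of $X$.
\end{proof}

\section{The Removal Lemma}\label{sec:removal}

Throughout this section, $O$ is an orbit of $\bG$ on $\bO^k$.

\subsection{Cubes}

For a family of tuples $(a^J)_{J\subseteq[k]}$, write $a^{<J}=(a^{J'})_{J'\subsetneq J}$. List the subsets of $[k]$ in order of nondecreasing size, and let $a^{\prec J}$ consist of the tuples whose index comes before $J$.

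\begin{lemma}[Cubes]\label{lem:cube}
There are tuples $a^J\in O$, for $J\subseteq[k]$, with the following properties.
\begin{enumerate}
\item[(i)] $a^J_i=a^{J\triangle\{i\}}_i$ for all $J$ and $i$.
\item[(ii)] For every $J$, the tuple $a^J$ is independent of $a^{\prec J}$ over $a^{<J}$.
\item[(iii)] For every $i$, the tuple $a^{[k]}$ is independent of $(a^J)_{J\not\ni i}$ over the point $a^{[k]}_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $a\in O$ and put $a^\emptyset=a$. Suppose that $a^J$ has been defined for $J\subseteq[j-1]$. Let
\[
H=\acl\{a^J_j:J\subseteq[j-1]\}.
\]
Choose the family $(a^{J\cup\{j\}})_{J\subseteq[j-1]}$ to have the same type over $H$ as $(a^J)_{J\subseteq[j-1]}$, and to be independent of it over $H$. After $k$ steps, (i) holds.

For $S\subseteq[k]$, let $r_j(S)$ be the rank of $\{a^J_s:s\in S,\ J\subseteq[j]\}$. We claim that
\begin{equation}\label{eq:rank}
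r_j(S)=\sum_{J\subseteq[j]}\rk(a_S/a_J).
\end{equation}
This is clear for $j=0$. At step $j$, let $A$ be the algebraic closure of the old points with positions in $S$, and let $A'$ be that of their new copies. The two families have the same type over $H$, so $A'\cap H=A\cap H$. Hence
\[
\rk(A'/AH)\le\rk(A'/A)\le\rk(A'/A'\cap H)=\rk(A'/H)=\rk(A'/AH).
\]
The first equality is modularity, and the second is the choice of the new family. Thus $\rk(A'/A)=\rk(A'/H)=\rk(A/H)$, which gives
\[
r_j(S)=r_{j-1}(S)+r_{j-1}(S\cup\{j\})-r_{j-1}(\{j\}).
\]
By induction and additivity, the last two terms together equal $\sum_{J\subseteq[j-1]}\rk(a_S/a_{J\cup\{j\}})$. This proves \eqref{eq:rank}. In particular, the whole cube has rank $\sum_{J\subseteq[k]}\rk(a/a_J)$.

Now fix $J_0\subseteq[k]$. List the sets $J$ in any order such that $J'$ comes before $J$ whenever $J'\triangle J_0\subsetneq J\triangle J_0$. By (i), the earlier tuples contain the point $a^J_i$ for every $i\in J\triangle J_0$. So the rank of $a^J$ over the earlier tuples is at most $\rk(a/a_{J\triangle J_0})$. These upper bounds add up to the rank of the whole cube. By additivity, each of them is an equality.

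Taking $J_0=\emptyset$ gives
\[
\rk(a/a_J)=\rk(a^J/a^{\prec J})\le\rk(a^J/a^{<J})\le\rk(a/a_J),
\]
which proves (ii). For (iii), take $J_0=[k]\setminus\{i\}$. List all the sets that omit $i$ first, and list $[k]$ next. The rank of $a^{[k]}$ over the earlier tuples is then $\rk(a/a_i)$, as required.
\end{proof}

\subsection{A product space for the orbit}

\begin{proposition}\label{prop:model}
There are a product $X=\prod_{J\subseteq[k]}F_J$, a tame action of a group $\Gamma$ on $X$, an orbit $X^*$ of $\Gamma$ with $\mu(X^*)>0$, and internal maps $\pi_1,\dots,\pi_k:X\to\bO\cup\{*\}$ with the following properties. Here $F_{[k]}$ is a single point, $\pi=(\pi_1,\dots,\pi_k)$, and probabilities refer to a uniform $u\in X^*$.
\begin{enumerate}
\item[(i)] The value $\pi_i(u)$ depends only on $u|_{[k]\setminus\{i\}}$.
\item[(ii)] The tuple $\pi(u)$ is uniform in $O$.
\item[(iii)] There is a real number $\kappa$ such that, for every $i$, every $([k]\setminus\{i\})$-cylinder $D$ and every $b\in O$,
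\[
\Pr[u\in D\mid\pi(u)=b]\le\kappa\Pr[u\in D\mid\pi_i(u)=b_i].
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Take the cube of Lemma~\ref{lem:cube}, and let $Q_J=\bG\cdot a^{<J}$ for $J\subseteq[k]$.

\paragraph{The space.}
For $J\neq[k]$, let $F_J=\bG_{a^{<J}}\cdot a^J$. Choose an internal map $\tau_J:Q_J\to\bG$ such that $\tau_J(w)\,a^{<J}=w$ for all $w\in Q_J$. For $u\in X$ and $J\neq[k]$, define $x^J=x^J(u)$ recursively by
\[
x^J=\begin{cases}\tau_J(x^{<J})\,u_J&\text{if }x^{<J}\in Q_J,\\ *&\text{otherwise.}\end{cases}
\]
Then $x^J(u)$ depends only on $u|_J$. Write $x(u)=(x^J(u))_{J\ne[k]}$, and let $X^*$ be the set of $u$ with $x(u)\in Q_{[k]}$.

The map $u\mapsto x(u)$ is a bijection from $X^*$ to $Q_{[k]}$, with inverse given by $u_J=\tau_J(x^{<J})^{-1}x^J$. By Lemma~\ref{lem:cube}(ii) and Lemma~\ref{lem:size},
\[
|X^*|=\prod_{J\neq[k]}\orb{a^J}{a^{\prec J}}\asymp\prod_{J\neq[k]}\orb{a^J}{a^{<J}}=|X|.
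\]
So $\mu(X^*)>0$.

\paragraph{The group.}
Let $\bG$ fix the symbol $*$. Let $\Gamma$ consist of the internal permutations $\gamma$ of $X$ such that $(\gamma u)|_L$ depends only on $u|_L$ for every $L$, and such that some $g\in\bG$ satisfies $x(\gamma u)=g\,x(u)$ for all $u$. This is an internal group, and it preserves $X^*$.

Suppose that $u^1,\dots,u^m$ and $v^1,\dots,v^m$ are points of $X$ and that $g\in\bG$ satisfies $x(v^r)=g\,x(u^r)$ for all $r$. Suppose also that
\[
u^r|_J=u^s|_J\iff v^r|_J=v^s|_J\qquad\text{for all }r,s,J.
\]
We construct $\gamma\in\Gamma$ with $\gamma u^r=v^r$ for all $r$. By induction on $|J|$, we let $(\gamma u)_J$ be the image of $u_J$ under a permutation of $F_J$ that depends on $w=(u_{J'})_{J'\subsetneq J}$. Note that $w$ determines $x^{<J}$.
\begin{itemize}
\item If $x^{<J}\in Q_J$, use $\tau_J(g\,x^{<J})^{-1}g\,\tau_J(x^{<J})$. This element fixes $a^{<J}$, so it permutes $F_J$. It gives $x^J(\gamma u)=g\,x^J(u)$. It also sends $u^r_J$ to $v^r_J$ whenever $u^r$ extends $w$, since here $x^J$ and $x^{<J}$ determine the $J$th coordinate.
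\item Otherwise, use any permutation that sends $u^r_J$ to $v^r_J$ for all $r$ such that $u^r$ extends $w$. One exists because the two families have the same pattern of equalities. In this case $x^J(\gamma u)=x^J(u)=*$.
\end{itemize}
There are finitely many patterns of equalities, and $\bG$ has finitely many orbits on tuples of any given length. So $\Gamma$ has finitely many orbits on $X^m$, and the action is tame. The case $m=1$ shows that $X^*$ is a single orbit.

\paragraph{The maps.}
Let $\pi_i(u)$ be the $i$th point of $x^{[k]\setminus\{i\}}(u)$, or $*$ if that tuple is $*$. Then (i) holds. If $x(u)=g\,a^{<[k]}$, then $\pi(u)=g\,a^{[k]}$ by Lemma~\ref{lem:cube}(i). This gives (ii).

For (iii), put $\varphi=(a^J)_{J\not\ni i}$. On $X^*$, the restriction $u|_{[k]\setminus\{i\}}$ and the tuple $(x^J(u))_{J\not\ni i}$ determine each other. Given $\pi_i(u)=b_i$, this tuple is uniform on a set of size $\orb{\varphi}{a^{[k]}_i}$. Given $\pi(u)=b$, it is uniform on a subset of that set, of size $\orb{\varphi}{a^{[k]}}$. The ratio of the two sizes does not depend on $b$. It is finite by Lemma~\ref{lem:cube}(iii) and Lemma~\ref{lem:size}.
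\end{proof}

\subsection{Proof of the removal lemma}

\begin{proposition}\label{prop:removal}
Let $S_1,\dots,S_k\subseteq\bO$ be internal, and suppose that $O\cap\prod_iS_i$ is null in $O$. Then there are internal sets $Z_i$, null in the projections $O_i$, such that $O$ is disjoint from $\prod_i(S_i\setminus Z_i)$.
\end{proposition}

\begin{proof}
Take $X$, $\Gamma$, $X^*$ and $\pi$ from Proposition~\ref{prop:model}, and let $\cI$ be the family of proper subsets of $[k]$. The set $T_i=\pi_i^{-1}(S_i)$ is a $([k]\setminus\{i\})$-cylinder, and $X^*\cap\bigcap_iT_i$ is null.

Let $h=\E[1_{X^*}\mid\cB_\cI]$, taken to be constant on orbits, and let $A=\{h>0\}$. Then $\mu(A)>0$. Since
\[
\E\Bigl[h\prod_i1_{T_i}\Bigr]=\mu\Bigl(X^*\cap\bigcap_iT_i\Bigr)=0,
\]
the set $A\cap\bigcap_iT_i$ is null. By Theorem~\ref{thm:box}, there is a box $C$ of positive measure that lies in $A$ up to a null set. Write $C=\bigcap_iC_i$, where $C_i$ is a $([k]\setminus\{i\})$-cylinder. We have $\mu(C\cap X^*)=\E[h1_C]>0$.

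For each $\gamma\in\Gamma$, the set $\gamma C$ also lies in $A$ up to a null set. So $\bigcap_i(\gamma C_i\cap T_i)$ is null. Apply Theorem~\ref{thm:hyper} with $e_i=\{J\subseteq[k]:i\notin J\}$. It gives null $([k]\setminus\{i\})$-cylinders $D_i^\gamma$ such that
\begin{equation}\label{eq:cover}
\gamma C\cap\bigcap_iT_i\ \subseteq\ \bigcup_iD_i^\gamma .
\end{equation}
We can choose them to depend internally on $\gamma$, by minimizing $\max_i|D_i^\gamma|$ subject to \eqref{eq:cover}.

From now on, let $\gamma\in\Gamma$ and $u\in X^*$ be uniform and independent. The maximum of $|D_i^\gamma|/|X^*|$ over $i$ and $\gamma$ is attained, so it is infinitesimal. Let $\beta$ be a positive infinitesimal bounding it. Define
\[
Z_i=\bigl\{y\in O_i:\ \Pr[u\in D_i^\gamma\mid\pi_i(u)=y]>\sqrt\beta\bigr\}.
\]
The point $\pi_i(u)$ is uniform in $O_i$. By Markov's inequality, $Z_i$ has density at most $\sqrt\beta$ in $O_i$.

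Suppose that some $b\in O$ has $b_i\in S_i\setminus Z_i$ for every $i$, and condition on $\pi(u)=b$. Then $u\in\bigcap_iT_i$. Since $\Gamma$ is transitive on $X^*$, the event $u\in\gamma C$ has probability $|C\cap X^*|/|X^*|$, which is not infinitesimal. On the other hand, \eqref{eq:cover} and Proposition~\ref{prop:model}(iii) bound the probability of this event by
\[
\sum_i\Pr[u\in D_i^\gamma\mid\pi(u)=b]\le\kappa\sum_i\Pr[u\in D_i^\gamma\mid\pi_i(u)=b_i]\le k\kappa\sqrt\beta .
\]
This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:removal}]
Suppose that the theorem fails for some $N,k,\eps$, and take a counterexample with $\delta=1/n$ for each $n$. In each of them $O\cap\prod_iS_i$ is nonempty, so $|\Omega|\to\infty$. Regard $\Omega$ as a structure with the single relation $O$. Its automorphism group contains the permutations induced by $G$. So it has at most $N$ orbits on quadruples, and $O$ is one of its orbits. Pass to a chain as in Theorem~\ref{thm:CH}, and apply Proposition~\ref{prop:removal} in the ultraproduct. By \L o\'s's theorem, the conclusion of Theorem~\ref{thm:removal} holds in some of the counterexamples, which is a contradiction.
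\end{proof}

\section{Property Testing}\label{sec:testing}

We regard a constraint system as a structure with one $q$-ary relation for each $\sigma\in[R]^q$. Its automorphism group is $\Aut(\cC)$.

Each proof in this section begins with a sequence of counterexamples $(\Omega_n,\cC_n,f_n)$ with fixed parameters $(N,q,R)$, in which $f_n\notin\cP(\cC_n)$ and $\rej(f_n)\to0$. This forces $|\Omega_n|\to\infty$, so we may pass to a chain as in Theorem~\ref{thm:CH}. Write $\cP_n=\cP(\cC_n)$. Let $\cC$, $\cP$ and $f$ be the ultraproducts of $\cC_n$, $\cP_n$ and $f_n$. Then $\rej(f)$ is infinitesimal.

For $g\in\bG$ and a positive integer $m$, let $f^{g,m}:\Omega_m\to[R]$ be the function $x\mapsto f(gx)$. There are finitely many orbits of $\bG$ on $\cC$ and finitely many constraints in $\cC_m$. A uniform $g$ sends each constraint to a uniform member of its orbit. Hence there is a real number $\lambda_m$ such that
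\begin{equation}\label{eq:window}
\Pr_g[f^{g,m}\notin\cP_m]\le\lambda_m\rej(f).
\end{equation}

\subsection{Erasing a small set}

\begin{proposition}\label{prop:local}
For every positive integer $K$ there is an internal null set $Z\subseteq\bO$ such that, on every nonempty set of at most $K$ points outside $Z$, the function $f$ agrees with some member of $\cP$.
\end{proposition}

\begin{proof}
Let $O$ be an orbit on $\bO^K$ and let $\sigma\in[R]^K$. Call the pair $(O,\sigma)$ \emph{rare} if the tuples of $O$ on which $f$ takes the values $\sigma$ form a null subset of $O$. For each rare pair, apply Proposition~\ref{prop:removal} with $S_i=f^{-1}(\sigma_i)$. Let $Z$ be the union of the finitely many null sets obtained.

Let $b$ be a $K$-tuple of points outside $Z$, with repetitions allowed. Let $O$ be its orbit, and let $\sigma$ list the values of $f$ on $b$. Then $(O,\sigma)$ is not rare. Choose $a\in O\cap M^K$, and let $m$ be large enough that $a\in\Omega_m^K$. For uniform $g\in\bG$, the probability that $f^{g,m}$ takes the values $\sigma$ on $a$ is not infinitesimal. By \eqref{eq:window}, this happens for some $g$ with $f^{g,m}\in\cP_m$.

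Thus, for every large $m$, some member of $\cP_m$ takes the values $\sigma$ on $a$. By symmetry, the same is true for each tuple in the orbit of $a$ under $\Aut(\Omega_m)$. The ultraproduct of these orbits is $O$, so some member of $\cP$ takes the values $\sigma$ on $b$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
If the theorem fails, take counterexamples with $\delta=1/n$. In each of them $f_n\notin\cP_n$, since otherwise $Z=\emptyset$ would work. Proposition~\ref{prop:local} and \L o\'s's theorem give a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:monotone}]
Apply Theorem~\ref{thm:local} with $K=q$, and change the value of $f$ to $R$ on $Z$. Any constraint violated by the new function has all its points outside $Z$. On those points the function agrees with a member of $\cP(\cC)$, so there is no such constraint.
\end{proof}

\subsection{Proof of Testability for Codes}

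\begin{proof}[Proof of Theorem~\ref{thm:code}]
Suppose that the theorem fails, and take counterexamples with
\[
\rej(f_n)<\dist(f_n,\cP_n)/n .
\]
In the ultraproduct, $\bG$ is transitive on $\bO$, and $\rej(f)/\dist(f,\cP)$ is infinitesimal.

\paragraph{Local determination.}
Call a pair in $\bO^2$ \emph{generic} if its orbit has positive measure in $\bO^2$. The other pairs lie in finitely many null orbits. By \L o\'s's theorem and transitivity, we can fix $m$ and $x_0\in\Omega_m$ such that
\[
Y=\{y\in\Omega_m:(x_0,y)\text{ is generic}\}
\]
has more than $(1-\Delta)|\Omega_m|$ elements. Two members of $\cP_m$ that agree on $Y$ are then equal. Consequently, for every $g\in\bG$, two members of $\cP$ that agree on $gY$ also agree at $gx_0$.

Let $x\in\bO$, and let $g$ be uniform subject to $gx_0=x$. For each $y\in Y$, the point $gy$ is uniform on a set of positive measure whose size does not depend on $x$. So there is a real number $\lambda$ such that, for every $x$ and every internal $Z\subseteq\bO$,
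\begin{equation}\label{eq:smooth}
\Pr_g[\,gY\cap Z\neq\emptyset\mid gx_0=x\,]\le\lambda\,|Z|/|\bO|.
\end{equation}

\paragraph{Correcting the function.}
Take $Z$ from Proposition~\ref{prop:local} with $K=q(|Y|+1)$. By \eqref{eq:smooth}, we can choose internally, for each $x\in\bO$, an element $g_x\in\bG$ with $g_xx_0=x$ and $g_xY\cap Z=\emptyset$. Some member of $\cP$ agrees with $f$ on $g_xY$, and all such members have the same value at $x$. Let $F(x)$ be this value. The function $F$ is internal.

If $x\notin Z$, then some member of $\cP$ agrees with $f$ on $g_xY\cup\{x\}$, so $F(x)=f(x)$. Now consider a constraint on points $x_1,\dots,x_q$. A single member of $\cP$ agrees with $f$ on $g_{x_1}Y\cup\dots\cup g_{x_q}Y$. It therefore agrees with $F$ at each of $x_1,\dots,x_q$, so $F$ does not violate the constraint. Hence $F\in\cP$, and the fraction $\eta$ of points where $F$ differs from $f$ is infinitesimal.

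\paragraph{The rejection probability.}
Choose $g\in\bG$ uniformly. Consider the event that $f$ and $F$ differ at $gx_0$ but agree on $gY$. Applying \eqref{eq:smooth} to the set where they differ shows that this event has probability at least $\eta(1-\lambda\eta)\ge\eta/2$.

When the event occurs, $f^{g,m}$ agrees on $Y$ with the member $x\mapsto F(gx)$ of $\cP_m$, but is not equal to it. So $f^{g,m}\notin\cP_m$. By \eqref{eq:window},
\[
\dist(f,\cP)\le\eta\le2\lambda_m\rej(f).
\]
This contradicts the fact that $\rej(f)/\dist(f,\cP)$ is infinitesimal.
\end{proof}

\end{document}
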